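\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{times}

\newcommand{\n}{\noindent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Eigenfunction expansions of symmetric stable processes]
{On the Eigenfunction Expansion of the Symmetric Stable Process in a Bounded Lipschitz Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized eigenfunctions of the $\alpha$-symmetric stable process killed on leaving a bounded Lipschitz domain in $\R^d$ satisfy $\|\varphi_n\|_\infty\leq C\lambda_n^{(d-1)/(2\alpha)}$, for every $\alpha\in(0,2)$. We also prove that the Riesz means of the eigenfunction expansion are uniformly bounded on $L^1$ and $L^\infty$ when their order exceeds $(d-1)/2$. Both exponents are optimal. For the Laplacian in smooth domains these are theorems of Grieser and Sogge. For stable processes with $d\geq2$, such eigenfunction bounds were known only away from the boundary.
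\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Fix $d\geq1$ and $0<\alpha<2$. The $\alpha$-symmetric stable process in $\R^d$ is the L\'evy process $X_t$ with
\[
\E_0\,e^{i\xi\cdot X_t}=e^{-t|\xi|^\alpha},\quad t>0,\quad \xi\in\R^d.
\]
Its generator is $-A$, where $A=(-\Delta)^{\alpha/2}$ is the fractional Laplacian. The excluded value $\alpha=2$ corresponds to Brownian motion.

Two basic questions about an eigenfunction expansion are how large its terms can be and how it can be summed. For the Laplacian both have sharp answers. On a closed manifold of dimension $d$, a normalized eigenfunction with eigenvalue $\mu^2$ is $O(\mu^{(d-1)/2})$; see H\"ormander \cite{Hor}. Grieser \cite{Gri} proved this up to the boundary of a smooth domain. Sogge \cite{Sog} obtained the corresponding bound for spectral clusters and showed that Riesz means of order greater than $(d-1)/2$ are uniformly bounded on $L^1$. The proofs use the wave equation and its finite speed of propagation, which the stable process lacks.

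For the killed stable process, the heat kernel gives only $\|\varphi_n\|_\infty\leq C\lambda_n^{d/(2\alpha)}$. In an interval, uniform bounds for the eigenfunctions were obtained by Kulczycki, Kwa\'snicki, Ma{\l}ecki and St\'os \cite{KKMS} for $\alpha=1$ and by Kwa\'snicki \cite{Kwa} for $\alpha\geq1/2$; see Zhang \cite{Zha} for the most recent results on the interval. In higher dimensions, Huang, Sire and Zhang \cite{HSZ} proved bounds of the classical type on compact subsets of the domain. Whether H\"ormander's bound holds up to the boundary when $d\geq2$ has, to our knowledge, remained open even for smooth domains. Nor do we know of a summability theorem at the classical index: the general multiplier theorems for heat kernels with polynomial decay (see \cite{COSY} and its references) do not reach it. In this paper we settle both questions in all bounded Lipschitz domains.

Let $D\subset\R^d$ be such a domain, let $\tau_D$ be the exit time of $X_t$ from $D$, and write
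\[
P_t^Df(x)=\E_x[f(X_t);\,\tau_D>t]=e^{-tA_D}f(x).
\]
The operator $A_D$ has eigenvalues $0<\lambda_1<\lambda_2\leq\cdots$, and we fix a corresponding orthonormal basis $\{\varphi_n\}$ of $L^2(D)$ consisting of real eigenfunctions. These are bounded and continuous on $D$; see \cite{BanKul}. We put $\mu_n=\lambda_n^{1/\alpha}$.

\begin{thm}\label{thm1.1}
Let $D\subset\R^d$ be a bounded Lipschitz domain and let $0<\alpha<2$. There is a constant $C=C(d,\alpha,D)$ such that
\begin{equation}\label{eq1.1}
\sum_{\mu\leq\mu_n\leq\mu+1}\varphi_n(x)^2\leq C(1+\mu)^{d-1},\quad x\in D,\quad\mu\geq0.
\end{equation}
In particular,
\begin{equation}\label{eq1.2}
\|\varphi_n\|_\infty\leq C\lambda_n^{(d-1)/(2\alpha)}.
\end{equation}
If $D$ is convex with inradius $\varrho$, then \eqref{eq1.2} holds with $C=C(d,\alpha)\varrho^{-1/2}$. The radial eigenfunctions of a ball satisfy the reverse of \eqref{eq1.2}, with another positive constant.
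\end{thm}

The Riesz means of order $\delta>0$ are
\[
S_\lambda^\delta f=\sum_{\lambda_n<\lambda}\Big(1-\frac{\lambda_n}{\lambda}\Big)^\delta\langle f,\varphi_n\rangle\varphi_n.
\]
We write $\|\cdot\|_{p\to p}$ for the operator norm on $L^p(D)$, and $C_0(D)$ for the continuous functions on $\overline D$ that vanish on $\partial D$.

\begin{thm}\label{thm1.2}
Let $D$ and $\alpha$ be as in Theorem \ref{thm1.1}, let $1\leq p\leq\infty$, and set $\delta_p=(d-1)|1/p-1/2|$. Then
\begin{equation}\label{eq1.3}
\|(A_D-\lambda e^{i\theta})^{-1}\|_{p\to p}\leq C\lambda^{-1}|\theta|^{-1-\delta_p},\quad\lambda\geq1,\quad0<|\theta|\leq\pi.
\end{equation}
If $\delta>\delta_p$, then $\sup_\lambda\|S_\lambda^\delta\|_{p\to p}<\infty$, and $\|S_\lambda^\delta f-f\|_p\to0$ as $\lambda\to\infty$ for every $f\in L^p(D)$ (for every $f\in C_0(D)$ if $p=\infty$). If $p\in\{1,\infty\}$ and $0<\delta\leq(d-1)/2$, then $\sup_\lambda\|S_\lambda^\delta\|_{p\to p}=\infty$.
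\end{thm}

We make no claim that $\delta_p$ is optimal for $1<p<\infty$.

\begin{remark}
The lower bound for the ball uses an idea of Ba\~nuelos and DeBlassie \cite{BanDeb}. The function $\lambda_1\varphi_1-A\varphi_1$ is a remainder carried by $D^c$. For $\alpha=2/m$ they use subordination and iterate the eigenvalue equation until the ordinary Laplacian appears, and they find that all contributions of the remainder have one sign. Algebraically, this compares $a^{\alpha/2}-b^{\alpha/2}$ with $a-b$, where $a=-\Delta$ and $b=\mu_1^2$. De Nitti, Fern\'andez-Real, Grube and Prasad \cite{DFGP} recently extended the comparison to all $\alpha$.

A similar comparison, with both $a$ and $b$ standing for the Laplacian, expresses the variation of the stable energy along a vector field as a positive mixture of variations of the classical Dirichlet integral (Lemma \ref{lem2.2}). The exterior remainder is never computed. Its contribution has a sign when the vector field points into $D$ (Lemma \ref{lem3.1}). An iteration resembling that of \cite{BanDeb} appears in Lemma \ref{lem5.1}, where it replaces finite speed of propagation for $\alpha<1$.
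\end{remark}

\begin{remark}
Several other tools are borrowed. The identity \eqref{eq2.7} is the fractional virial identity of Boulenger, Himmelsbach and Lenzmann \cite{BHL}. The choice of weight, and its use to bound the mass in balls, go back to Morawetz \cite{Mor} and to Perthame and Vega \cite{PerVeg}. Lemma \ref{lem3.1} is a one-sided substitute for the Pohozaev identity of Ros-Oton and Serra \cite{RosSer}. It is proved by the method of inward translations of Savar\'e \cite{Sav}, which Borthagaray and Nochetto \cite{BorNoc} adapted to the fractional Laplacian. In Section \ref{sec5} we conjugate the resolvent by a weight, following Combes and Thomas \cite{ComTho}, and we prove optimality by transplantation as in \cite{KST}.
\end{remark}

\section{Preliminaries}\label{sec2}

Functions on $D$ are extended by zero. The norm and inner product of $L^2(\R^d)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and the Fourier transform is unitary. Unless stated otherwise, constants depend only on $d$, $\alpha$ and $D$. The parameters $\lambda$ and $\mu$ are always related by $\lambda=\mu^\alpha$. Functions are real until Section \ref{sec5}.

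The Dirichlet form of $X_t$, defined on $H^{\alpha/2}=H^{\alpha/2}(\R^d)$, is
\[
\cE(f,h)=\int|\xi|^\alpha\hat f\,\overline{\hat h}\,d\xi
=\frac{c_{d,\alpha}}2\iint\frac{(f(x)-f(y))(h(x)-h(y))}{|x-y|^{d+\alpha}}\,dx\,dy,
\]
and $\cE(f)=\cE(f,f)$. Let $\cF$ consist of the functions in $H^{\alpha/2}$ that vanish a.e.\ outside $D$. Since $D$ is Lipschitz, $C_c^\infty(D)$ is dense in $\cF$, and so $A_D$ is the operator of the form $(\cE,\cF)$; see \cite[Section 1.4.2]{Grv} and \cite[Section 4.4]{FOT}. The kernel of $P_t^D$ is the uniformly convergent sum $p_D(t,x,y)=\sum e^{-\lambda_nt}\varphi_n(x)\varphi_n(y)$. It is dominated by the stable density, whence
\begin{equation}\label{eq2.1}
0\leq p_D(1/\lambda,x,y)\leq C(d,\alpha)\,\mu^d(1+\mu|x-y|)^{-d-\alpha}.
\end{equation}

We use subordination in its resolvent form. With $\sigma(dt)=\pi^{-1}\sin(\pi\alpha/2)\,t^{\alpha/2}\,dt$,
\begin{equation}\label{eq2.2}
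a^{\alpha/2}=\int_0^\infty\frac{a}{a+t}\,\frac{\sigma(dt)}{t},\quad a\geq0.
\end{equation}
Subtracting two instances of this formula gives
\begin{equation}\label{eq2.3}
\frac{a^{\alpha/2}-b^{\alpha/2}}{a-b}=\int_0^\infty\frac{\sigma(dt)}{(a+t)(b+t)}.
\end{equation}
For $t>0$ we write
\[
f_t=(t-\Delta)^{-1}f.
\]
Letting $b\to a=|\xi|^2$ in \eqref{eq2.3}, we obtain
\begin{equation}\label{eq2.4}
\frac\alpha2\,\cE(f)=\int_0^\infty\|\nabla f_t\|^2\,\sigma(dt).
\end{equation}

Our first lemma provides a vector field that points well into $D$.

\begin{lem}\label{lem2.1}
There are $Z\in C_c^\infty(\R^d;\R^d)$ and $\eps_0>0$ such that $x+\eps(Z(x)+e)\in D$ whenever $x\in D$, $|e|\leq1$ and $0\leq\eps\leq\eps_0$.
\end{lem}

\begin{proof}
Cover $\overline D$ by finitely many balls $B_k$ for which there are vectors $v_k$ with the following property: $y+\eps(v_k+e)\in D$ for all $y\in D\cap2B_k$, all $|e|\leq1$ and all small $\eps\geq0$. For a ball well inside $D$ take $v_k=0$. In a Lipschitz chart take a large multiple of the inward vertical direction. Choose nonnegative $\eta_k\in C_c^\infty(B_k)$ with $\sum\eta_k=1$ on $\overline D$, and put $Z=\sum\eta_kv_k$. Then
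\[
x+\eps(Z(x)+e)=x+\sum_k\eps\eta_k(x)(v_k+e).
\]
Add the terms one at a time. If $\eps$ is small, all partial sums lie in $2B_k$ for each $k$ with $\eta_k(x)\neq0$, so each step stays in $D$.
\end{proof}

Let $C_b^\infty$ denote the smooth vector fields that are bounded together with all their derivatives. For $V\in C_b^\infty$ and small $\eps$, the map $T_\eps(x)=x+\eps V(x)$ is a diffeomorphism of $\R^d$. Let $J_\eps$ be its Jacobian, and define the unitary operator $U_\eps=U_\eps^V$ by
\[
(U_\eps f)(T_\eps x)=J_\eps(x)^{-1/2}f(x).
\]

\begin{lem}\label{lem2.2}
For $V\in C_b^\infty$ there is a bounded quadratic form $\cE_V$ on $H^{\alpha/2}$, depending linearly on $V$, such that
\begin{equation}\label{eq2.5}
|\cE(U_\eps f)-\cE(f)-\eps\,\cE_V(f)|\leq C_V\,\eps^2\|f\|^2_{H^{\alpha/2}}
\end{equation}
for small $\eps$. If $f$ is a Schwartz function and $L_V=V\cdot\nabla+\frac12\operatorname{div}V$, then
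\begin{equation}\label{eq2.6}
\cE_V(f)=-2\int_0^\infty\langle-\Delta f_t,L_Vf_t\rangle\,\sigma(dt).
\end{equation}
In particular, if $V=\nabla\psi$, then
\begin{equation}\label{eq2.7}
-\frac12\,\cE_{V}(f)=\int_0^\infty\!\!\int\Big(D^2\psi(\nabla f_t,\nabla f_t)-\frac14(\Delta^2\psi)f_t^2\Big)dx\,\sigma(dt).
\end{equation}
\end{lem}

\begin{proof}
A change of variables gives
\[
\cE(U_\eps f)=\frac{c_{d,\alpha}}2\iint\frac{\big((J_\eps^{-1/2}f)(x)-(J_\eps^{-1/2}f)(y)\big)^2}{|x-y|^{d+\alpha}}\cdot
\frac{J_\eps(x)J_\eps(y)|x-y|^{d+\alpha}}{|T_\eps x-T_\eps y|^{d+\alpha}}\,dx\,dy.
\]
The last factor is smooth in $\eps$, with derivatives bounded uniformly in $x\neq y$. Also, $J_\eps^{-1/2}$ depends smoothly on $\eps$ in the space of bounded Lipschitz functions, and these are multipliers of $H^{\alpha/2}$. Taylor's formula gives \eqref{eq2.5}.

For Schwartz $f$ we have $U_\eps f=f-\eps L_Vf+O(\eps^2)$ in $H^1$. Hence $\cE_V(f)=-2\langle Af,L_Vf\rangle$, which is linear in $V$. By \eqref{eq2.2},
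\[
\langle Af,L_Vf\rangle=\int_0^\infty\langle-\Delta f_t,L_V(t-\Delta)f_t\rangle\,\frac{\sigma(dt)}t.
\]
Since $L_V$ is antisymmetric, $\langle\Delta f_t,L_V\Delta f_t\rangle=0$, and \eqref{eq2.6} follows. (In Fourier variables this is \eqref{eq2.3}.) Integration by parts in $x$ gives \eqref{eq2.7}.
\end{proof}

Finally, for a given $\mu\geq1$ put $\|f\|_{(\beta)}=\|(\mu+|\xi|)^\beta\hat f\|$.

\begin{lem}\label{lem2.3}
Suppose $V\in C_b^\infty$, $|V|\leq C_0$ and $|DV|\leq C_0\mu$. There are $c,C>0$, depending only on $C_0$ and $d$, such that
\[
\|U_\eps f-f\|_{(\beta-1)}\leq C\eps\|f\|_{(\beta)},\quad0\leq\beta\leq1,\quad0<\eps\leq c/\mu.
\]
\end{lem}

\begin{proof}
We have $U_\eps^*f=J_\eps^{1/2}f\circ T_\eps$, $|J_\eps^{1/2}-1|\leq C\eps\mu$ and $\|f\circ T_\eps-f\|\leq C\eps\|\nabla f\|$. Therefore
\[
\|U_\eps f-f\|=\|U_\eps^*f-f\|\leq C\eps\|f\|_{(1)}.
\]
This is the case $\beta=1$. The case $\beta=0$ follows by duality, and the others by interpolation.
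\end{proof}

\section{Proof of Theorem \ref{thm1.1}}\label{sec3}

For $R>0$ define
\[
\psi_R(x)=(R^2+|x|^2)^{1/2},\qquad w_R=R^2\psi_R^{-3},\qquad
M_R(f)=\sup_{\rho\geq R}\,\sup_{y\in\R^d}\int w_\rho(x-y)f(x)^2\,dx.
\]
Then $\nabla\psi_R\in C_b^\infty$, $|\nabla\psi_R|\leq1$ and $w_RI\leq D^2\psi_R\leq R^{-1}I$. Also $M_R(f)\leq\|f\|^2/R$, and
\begin{equation}\label{eq3.1}
\int_{B(y,\rho)}f^2\leq2^{3/2}\rho\,M_R(f),\quad\rho\geq R.
\end{equation}
Let $E_\mu$ be the span of the $\varphi_n$ with $\mu\leq\mu_n\leq\mu+1$. If $\mu\geq1$ and $u\in E_\mu$, then
\begin{equation}\label{eq3.2}
g=(A_D-\lambda)u\quad\text{satisfies}\quad g\in E_\mu,\quad\|g\|\leq C\frac\lambda\mu\|u\|.
\end{equation}

The proof rests on three lemmas, which are proved in Section \ref{sec4}. In the first, $Z$ is any field with the property in Lemma \ref{lem2.1}. In the other two, the constants depend only on $d$ and $\alpha$, and $\psi_R$ and $w_R$ may be centered at any point.

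\begin{lem}\label{lem3.1}
Let $\mu\geq1$, $u\in E_\mu$ and $\|u\|=1$. Let $Y\in C_b^\infty$ satisfy $|Y|\leq1$ and $|DY|\leq\mu$. Then $\cE_{Z+Y}(u)\geq-C\lambda$, with $C$ independent of $\mu$, $u$ and $Y$. If $A_Du=\lambda u$, then $\cE_{Z+Y}(u)\geq0$.
\end{lem}

\begin{lem}\label{lem3.2}
For $f\in H^{\alpha/2}$ and $R>0$,
\[
\int_0^\infty\!\!\int w_R|\nabla f_t|^2\,dx\,\sigma(dt)\leq-\frac12\,\cE_{\nabla\psi_R}(f)+CR^{-\alpha}M_R(f).
\]
\end{lem}

\begin{lem}\label{lem3.3}
Let $u$ be in the domain of $A_D$, let $\lambda,R>0$, and put $g=(A_D-\lambda)u$. Then
\[
\lambda\int w_Ru^2\leq C\Big(\int_0^\infty\!\!\int w_R|\nabla u_t|^2\,dx\,\sigma(dt)+R^{-\alpha}M_R(u)+\frac{\|g\|^2}{\lambda R}\Big).
\]
\end{lem}

Granting these, we first prove \eqref{eq1.1}. Only finitely many eigenfunctions have $\mu_n\leq2$, so we may assume $\mu\geq1$. Let $u\in E_\mu$ with $\|u\|=1$. Apply Lemma \ref{lem3.1} with $Y=\nabla\psi_R$, where $R\geq1/\mu$ and the center is arbitrary. Since $|\cE_Z(u)|\leq C\|u\|_{H^{\alpha/2}}^2\leq C\lambda$, and in view of \eqref{eq3.2}, there is $\Gamma=\Gamma(d,\alpha,D)$ such that
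\begin{equation}\label{eq3.3}
-\cE_{\nabla\psi_R}(u)\leq\Gamma\lambda,\qquad\frac{\|g\|^2}{\lambda R}\leq\Gamma\lambda.
\end{equation}
For the rest of this argument, constants depend only on $d$ and $\alpha$.

Let $K\geq1$ and $R_0=K/\mu$. Combine Lemmas \ref{lem3.2} and \ref{lem3.3} with \eqref{eq3.3}, and take the supremum over all centers and all $R\geq R_0$. This gives
\[
M_{R_0}(u)\leq C\Gamma+CK^{-\alpha}M_{R_0}(u).
\]
As $M_{R_0}(u)$ is finite, a large choice of $K=K(d,\alpha)$ yields $M_{R_0}(u)\leq C\Gamma$. Put $B_j=B(x,2^jR_0)$. By \eqref{eq2.1}, the Schwarz inequality and \eqref{eq3.1},
\begin{equation}\label{eq3.4}
|P_{1/\lambda}^Du(x)|\leq C\sum_{j=0}^\infty\frac{2^{-j\alpha}}{|B_j|}\int_{B_j}|u|
\leq C\sum_{j=0}^\infty2^{-j\alpha}\big(\Gamma(2^jR_0)^{1-d}\big)^{1/2}\leq C\Gamma^{1/2}\mu^{(d-1)/2}.
\end{equation}
The supremum of $|P_{1/\lambda}^Du(x)|^2$ over unit vectors $u\in E_\mu$ equals
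\[
\sum_{\mu\leq\mu_n\leq\mu+1}e^{-2\lambda_n/\lambda}\varphi_n(x)^2.
\]
Here $\lambda_n/\lambda\leq2^\alpha$, so \eqref{eq1.1} and \eqref{eq1.2} follow.

Next suppose $D$ is convex and contains $B(0,\varrho)$. The asserted bound is invariant under dilations, so we may take $\mu=\mu_n=1$. Choose $Z\in C_c^\infty$ equal to $-x/\varrho$ near $\overline D$. For $x\in D$, $|e|\leq1$ and $0\leq\eps<\varrho$,
\[
x+\eps(Z(x)+e)=\Big(1-\frac\eps\varrho\Big)x+\frac\eps\varrho\,(\varrho e)\in D.
\]
The function $U_\eps^Z\varphi_n$ is a dilation of $\varphi_n$, with energy $(1-\eps/\varrho)^{-\alpha}\lambda$. Thus $\cE_Z(\varphi_n)=\alpha\lambda/\varrho$. By the last assertion of Lemma \ref{lem3.1}, \eqref{eq3.3} holds for $u=\varphi_n$ with $g=0$ and $\Gamma=\alpha/\varrho$. Now \eqref{eq3.4} gives the bound for convex domains.

Finally, let $D$ be the unit ball and let $u$ be a normalized radial eigenfunction with eigenvalue $\lambda$. There are infinitely many of these, because the radial functions form an invariant subspace. Let $S(a)$ be the quotient \eqref{eq2.3} with $b=\mu^2$. It is positive and decreasing in $a$. Put
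\[
H=S(-\Delta)u=\int_0^\infty u_t\,\frac{\sigma(dt)}{t+\mu^2}.
\]
Then $\|H\|_\infty\leq S(0)\|u\|_\infty=\mu^{\alpha-2}\|u\|_\infty$. Moreover $(-\Delta-\mu^2)H=(A-\lambda)u$, which vanishes in $D$. So in $D$ the radial function $H$ is $H(0)$ times a normalized Bessel function, and
\[
|H(x)|\leq C\mu^{\alpha-2}\|u\|_\infty(1+\mu|x|)^{-(d-1)/2},\quad x\in D.
\]
On the other hand, $\cE(u)=\lambda$ implies that at least half of the mass of $|\hat u|^2$ lies in $\{|\xi|^\alpha\leq2\lambda\}$. Therefore
\[
c\mu^{\alpha-2}=\tfrac12S(2^{2/\alpha}\mu^2)\leq\langle H,u\rangle\leq\|H\|_{L^2(D)}\leq C\mu^{\alpha-2}\mu^{-(d-1)/2}\|u\|_\infty,
\]
which is the reverse of \eqref{eq1.2}.\hfill$\square$

\section{Proof of Lemmas \ref{lem3.1}--\ref{lem3.3}}\label{sec4}

\n{\bf Proof of Lemma \ref{lem3.1}}. Let $V=Z+Y$, $0<\eps\leq c/\mu$ and $h=h^V_\eps=U^V_\eps u-u$. By Lemma \ref{lem2.1}, $T_\eps(D)\subset D$, so $h\in\cF$. Put $q(v)=\cE(v)-\lambda\|v\|^2$. Since $U_\eps$ is unitary and $h$ is an admissible test function,
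\[
\cE(U_\eps u)-\cE(u)=q(u+h)-q(u)=2\langle g,h\rangle+q(h).
\]
Split $\hat h$ at $|\xi|^\alpha=2\lambda$ and use Lemma \ref{lem2.3} with $\beta=0$. We get
\[
\lambda\|h\|^2\leq\tfrac12\cE(h)+C\lambda\mu^2\|h\|_{(-1)}^2\leq\tfrac12\cE(h)+C\lambda\mu^2\eps^2.
\]
Let $\Theta=\|g\|_{(1/2)}\|u\|_{(1/2)}$, with $\Theta=0$ if $g=0$. Lemma \ref{lem2.3} with $\beta=1/2$ gives $|\langle g,h\rangle|\leq C\eps\Theta$. Hence
\begin{equation}\label{eq4.1}
\tfrac12\cE(h_\eps^V)\leq\cE(U^V_\eps u)-\cE(u)+C\eps\Theta+C\lambda\mu^2\eps^2.
\end{equation}
Dividing by $\eps$ and letting $\eps\to0^+$, we obtain $\cE_V(u)\geq-C\Theta$. This proves the last assertion of the lemma. By \eqref{eq3.2}, the first will follow once we show that
\begin{equation}\label{eq4.2}
N:=\sup\big\{\|v\|_{(1/2)}^2:\ v\in E_\mu,\ \|v\|=1\big\}\leq C\mu.
\end{equation}

Let $e$ be a constant vector with $|e|\leq1$, and let $\tau f=f(\cdot-\eps e)$. Then $U_\eps^{Z+e}=\tau U_\eps^Z$. Consequently
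\[
\tau u-u=h_\eps^{Z+e}-\tau h_\eps^Z,\qquad
\cE(U_\eps^{Z+e}u)=\cE(U_\eps^Zu)\leq\cE(u)+C\eps\lambda.
\]
Applying \eqref{eq4.1} with $Y=e$ and with $Y=0$, we find
\[
\cE(\tau u-u)\leq C\eps(\lambda\mu+\Theta),\quad0<\eps\leq c/\mu.
\]
The average of $|1-\exp(i\eps e\cdot\xi)|^2$ over $|e|\leq1$ is bounded below by a positive constant when $\eps|\xi|\geq1$. Taking $\eps=1/k$ therefore gives
\[
\int_{|\xi|\geq k}|\xi|^\alpha|\hat u|^2\,d\xi\leq Ck^{-1}(\lambda\mu+\Theta),\quad k\geq\mu/c.
\]
Summing over the shells $2^jk\leq|\xi|<2^{j+1}k$, we arrive at
\begin{equation}\label{eq4.3}
\int_{|\xi|\geq k}|\xi|\,|\hat u|^2\,d\xi\leq Ck^{-\alpha}(\lambda\mu+\Theta),\quad k\geq\mu/c.
\end{equation}
Use this first with $u=\varphi_n$ and with $\mu_n$ in place of $\mu$, so that $\Theta=0$. It shows that $\varphi_n\in H^{1/2}$ whenever $\mu_n\geq1$. Hence $N<\infty$. For a general unit vector $u\in E_\mu$, \eqref{eq3.2} gives $\Theta\leq CN\lambda/\mu$. Now \eqref{eq4.3} with $k=K\mu$ yields
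\[
N\leq(1+K)\mu+CK^{-\alpha}(\mu+N/\mu).
\]
Since $\mu\geq1$, a large fixed $K$ gives \eqref{eq4.2}.\hfill$\square$

\bigskip
\n{\bf Proof of Lemma \ref{lem3.2}}. Write $M=M_R(f)$. The supremum defining $M$ runs over all centers, so Minkowski's inequality gives
\[
\int w_\rho\,|k*f|^2\leq\|k\|_1^2\,M,\quad k\in L^1,\quad\rho\geq R.
\]
The kernel of $t(t-\Delta)^{-1}$ is a probability density whose gradient has $L^1$ norm $C\sqrt t$. Also $\Delta f_t=tf_t-f$. Thus for $\rho\geq R$,
\begin{equation}\label{eq4.4}
\int w_\rho f_t^2\leq\frac M{t^2},\qquad\int w_\rho|\nabla f_t|^2\leq\frac{CM}t,\qquad\int w_\rho(\Delta f_t)^2\leq4M.
\end{equation}
In particular, $\int w_\rho|\Delta(f_t^2)|\leq CM/t$.

Both sides of the inequality in the lemma are continuous on $H^{\alpha/2}$, by \eqref{eq2.4} and the bound $M_R(f)\leq\|f\|^2/R$. So we may assume that $f$ is a Schwartz function. In view of \eqref{eq2.7} and $D^2\psi_R\geq w_RI$, it is enough to prove
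\begin{equation}\label{eq4.5}
\int_0^\infty|I_t|\,\sigma(dt)\leq CR^{-\alpha}M,\quad\text{where}\quad I_t=\int(\Delta^2\psi_R)f_t^2.
\end{equation}
We have $\partial_\rho\psi_\rho=\rho/\psi_\rho$, and direct differentiation shows
\[
|\Delta^2\psi_\rho|\leq C\rho^{-2}w_\rho,\qquad|\Delta\partial_\rho\psi_\rho|\leq C\rho^{-1}w_\rho.
\]
For $\ell\geq R$ write $\psi_R=\psi_\ell-\int_R^\ell\partial_\rho\psi_\rho\,d\rho$. Integrating by parts,
\[
I_t=\int(\Delta^2\psi_\ell)f_t^2\,dx-\int_R^\ell\!\!\int(\Delta\partial_\rho\psi_\rho)\,\Delta(f_t^2)\,dx\,d\rho.
\]
Hence, by \eqref{eq4.4},
\[
|I_t|\leq CM\big(\ell^{-2}t^{-2}+t^{-1}\log(\ell/R)\big).
\]
With $\ell=\max(R,t^{-1/2})$ this gives
\[
\int_0^\infty|I_t|\,\sigma(dt)\leq CM\int_0^{R^{-2}}t^{\alpha/2-1}\Big(1+\log\frac1{R\sqrt t}\Big)dt+CMR^{-2}\int_{R^{-2}}^\infty t^{\alpha/2-2}\,dt.
\]
Both integrals converge because $0<\alpha<2$, and \eqref{eq4.5} follows.\hfill$\square$

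\bigskip
\n{\bf Proof of Lemma \ref{lem3.3}}. Let $M=M_R(u)$, $\chi=w_R^{1/2}$ and $v=\chi u$. Then
\[
\chi\leq R^{-1/2},\qquad|\nabla\chi|\leq CR^{-1}\chi,\qquad|\Delta\chi|\leq CR^{-2}\chi.
\]
We start from the identity
\[
\cE(v)-\cE(u,\chi^2u)=\frac{c_{d,\alpha}}2\iint\frac{(\chi(x)-\chi(y))^2u(x)u(y)}{|x-y|^{d+\alpha}}\,dx\,dy.
\]
The numerator is at most
\[
C\min(1,R^{-2}|x-y|^2)\,\big(\chi(x)^2+\chi(y)^2\big)\big(u(x)^2+u(y)^2\big)
\]
in absolute value. Since $\int\chi(x)^2u(x+h)^2\,dx\leq M$ for every $h$, the double integral is $O(R^{-\alpha}M)$. Next, $\chi^2u\in\cF$, so $\cE(u,\chi^2u)=\lambda\|v\|^2+\langle\chi g,v\rangle$, and
\[
|\langle\chi g,v\rangle|\leq\frac\lambda2\|v\|^2+\frac{\|g\|^2}{2\lambda R}.
\]
Thus
\begin{equation}\label{eq4.6}
\frac\lambda2\|v\|^2\leq\cE(v)+CR^{-\alpha}M+\frac{\|g\|^2}{2\lambda R}.
\end{equation}

We estimate $\cE(v)$ by \eqref{eq2.4}. As $\|\nabla v_t\|^2\leq\|v\|^2/t\leq M/t$, the range $t\leq R^{-2}$ contributes at most $CR^{-\alpha}M$. For $t\geq R^{-2}$ we use
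\[
v_t=\chi u_t+(t-\Delta)^{-1}\big(2\nabla\chi\cdot\nabla u_t+u_t\Delta\chi\big).
\]
The operator $\nabla(t-\Delta)^{-1}$ has norm at most $t^{-1/2}\leq R$ on $L^2$. Together with \eqref{eq4.4} this gives
\[
\|\nabla v_t\|^2\leq C\|\chi\nabla u_t\|^2+CR^{-2}\|\chi u_t\|^2\leq C\int w_R|\nabla u_t|^2+CR^{-2}t^{-2}M.
\]
Integrating against $\sigma$ over $t\geq R^{-2}$ and inserting the result in \eqref{eq4.6} finishes the proof.\hfill$\square$

\section{Proof of Theorem \ref{thm1.2}}\label{sec5}

From now on functions may be complex, and $\cE$ is sesquilinear. Let $Q=A_D^{1/\alpha}$, so that $Q\varphi_n=\mu_n\varphi_n$. Fix $\gamma$ with $d/2<\gamma<d/2+\alpha$. For $R>0$ and $y\in\R^d$ define
\[
W(x)=\big(1+R^{-2}|x-y|^2\big)^{\gamma/2},\qquad\Lambda=(Q+R^{-1})^{(\alpha-1)/2},
\]
and
\[
\cC(v,h)=\cE(W^{-1}v,Wh)-\cE(v,h),\qquad[v]_R=\|(R^{-1}+|\xi|)^{(\alpha-1)/2}\hat v\|.
\]
We need two more lemmas, which are proved in Section \ref{sec6}. Their constants do not depend on $R$ or $y$.

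\begin{lem}\label{lem5.1}
For $v\in\cF$ we have $[v]_R\leq C\|\Lambda v\|$.
\end{lem}

\begin{lem}\label{lem5.2}
For $v,h\in\cF$ we have $|\cC(v,h)|\leq CR^{-1}[v]_R[h]_R$.
\end{lem}

Let $z=\lambda e^{i\theta}$ be as in \eqref{eq1.3}, and put $G=(A_D-z)^{-1}$ and $\kappa=\mu|\theta|$. Fix $y\in D$ and let $f=p_D(1/\lambda,y,\cdot)$. The main step is the estimate
\begin{equation}\label{eq5.1}
\|Gf\|_1\leq C\lambda^{-1}|\theta|^{-(d+1)/2},
\end{equation}
uniformly in $y$. We will use the elementary relation
\begin{equation}\label{eq5.2}
|\tau^\alpha-z|\asymp(\tau+\mu)^{\alpha-1}\big(|\tau-\mu|+\kappa\big),\quad\tau\geq0.
\end{equation}
We will also use that, by \eqref{eq1.1}, every function $\Phi$ satisfies
\begin{equation}\label{eq5.3}
\|\Phi(Q)f\|^2=\sum_n|\Phi(\mu_n)|^2e^{-2\lambda_n/\lambda}\varphi_n(y)^2
\leq C\sum_{k=0}^\infty(1+k)^{d-1}e^{-2(k/\mu)^\alpha}\sup_{[k,k+1]}|\Phi|^2.
\end{equation}

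If $\kappa\leq1$, then \eqref{eq5.2} and \eqref{eq5.3} give
\[
\|Gf\|\leq C\mu^{1-\alpha}\mu^{(d-1)/2}\kappa^{-1}=C\lambda^{-1}|\theta|^{-1}\mu^{(d-1)/2}.
\]
Since $\mu\leq1/|\theta|$ and $D$ is bounded, \eqref{eq5.1} follows.

Now suppose $\kappa\geq1$. Take $R=K/\kappa$, where $K\geq\pi$ will be fixed shortly, and note that $\mu R\geq K/\pi\geq1$. Set
\[
b=\mu^{(1-\alpha)/2},\qquad\omega=(\mu^{d-1}/\kappa)^{1/2}.
\]
The operator $\Lambda^jG$ is a function of $Q$, whose modulus at $\tau$ we call $m_j(\tau)$. By \eqref{eq5.2}, for $j=0,1,2$ and with constants independent of $K$,
\begin{equation}\label{eq5.4}
m_j(\tau)\leq
\begin{cases}
C(\tau+\mu)^{(1-\alpha)(1-j/2)}\big(|\tau-\mu|+\kappa\big)^{-1},&\tau\geq\mu/2,\\[3pt]
Cb^{2-j}\mu^{-1}(\mu R)^{j(1-\alpha)_+/2},&0\leq\tau\leq\mu/2.
\end{cases}
\end{equation}
Lemmas \ref{lem5.1} and \ref{lem5.2} give a constant $C_1$ such that
\begin{equation}\label{eq5.5}
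|\cC(v,h)|\leq C_1R^{-1}\|\Lambda v\|\,\|\Lambda h\|,\quad v,h\in\cF.
\end{equation}
By \eqref{eq5.4} with $j=2$,
\[
R^{-1}\|\Lambda^2G\|_{2\to2}\leq C\big(K^{-1}+(\mu R)^{-\min(\alpha,1)}\big)\leq CK^{-\min(\alpha,1)}.
\]
We fix $K$ so large that
\begin{equation}\label{eq5.6}
C_1R^{-1}\|\Lambda^2G\|_{2\to2}\leq\tfrac12.
\end{equation}
For $j=0,1$ we then have
\begin{equation}\label{eq5.7}
\|\Lambda^jG\|_{2\to2}\leq Cb^{2-j}\kappa^{-1},\qquad\|\Lambda^jGf\|\leq Cb^{2-j}\omega.
\end{equation}
The first bound is immediate from \eqref{eq5.4}. For the second, in the range $\tau\geq\mu/2$ use \eqref{eq5.3} and $\sum_k(|k-\mu|+\kappa)^{-2}\leq C/\kappa$. In the range $\tau\leq\mu/2$ use $m_j\leq Cb^{2-j}(R/\mu)^{1/2}$ and $\|f\|\leq C\mu^{d/2}$.

Next, $0\leq W-1\leq C(s^{1/2}+s^\gamma)$ with $s=|x-y|/R$. Since $1/2<\gamma<d/2+\alpha$ and $\mu R\geq1$, it follows from \eqref{eq2.1} that
\[
\|(W-1)f\|\leq C\mu^{d/2}(\mu R)^{-1/2}\leq C\kappa\omega.
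\]
Combining this with \eqref{eq5.7}, we get
\begin{equation}\label{eq5.8}
\|\Lambda^jG(Wf)\|\leq Cb^{2-j}\omega,\quad j=0,1.
\end{equation}

Let $v=WGf\in\cF$. Testing the equation for $Gf$ against $Wh$, where $h\in\cF$, gives
\[
\cE(v,h)-z\langle v,h\rangle=\langle Wf,h\rangle-\cC(v,h).
\]
By \eqref{eq5.5} and the Riesz representation theorem, $\cC(v,h)=\langle\zeta,\Lambda h\rangle$ for some $\zeta\in L^2(D)$ with $\|\zeta\|\leq C_1R^{-1}\|\Lambda v\|$. Taking $h=\varphi_n$ for each $n$, we see that
\[
v=G(Wf)-\Lambda G\zeta.
\]
Apply $\Lambda$ to this identity. Since $\|\Lambda v\|<\infty$, \eqref{eq5.6} and \eqref{eq5.8} give $\|\Lambda v\|\leq Cb\omega$. Hence $\|\zeta\|\leq C\kappa b\omega$. Returning to the identity and using \eqref{eq5.7} and \eqref{eq5.8}, we obtain $\|v\|\leq Cb^2\omega$. Finally, $\gamma>d/2$, so
\[
\|Gf\|_1\leq\|W^{-1}\|\,\|v\|\leq CR^{d/2}b^2\omega\leq C\mu^{1-\alpha}\mu^{(d-1)/2}\kappa^{-(d+1)/2}=C\lambda^{-1}|\theta|^{-(d+1)/2}.
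\]
This proves \eqref{eq5.1}.

The estimate \eqref{eq5.1} bounds $\|GP_{1/\lambda}^D\|_{1\to1}$. Since each $P_t^D$ is a contraction on $L^1(D)$ and
\[
G=e^{z/\lambda}GP_{1/\lambda}^D+\int_0^{1/\lambda}e^{zt}P_t^D\,dt,
\]
we obtain \eqref{eq1.3} for $p=1$. The case $p=\infty$ follows by duality and the case $p=2$ from the spectral theorem. The Riesz--Thorin theorem gives the rest.

We turn to the Riesz means. For $\lambda\leq1$ only finitely many eigenfunctions are involved, so let $\lambda\geq1$. For $\delta>0$,
\[
S_\lambda^\delta=\frac1{2\pi i}\oint_{|z|=\lambda}\Big(1-\frac z\lambda\Big)^\delta(z-A_D)^{-1}\,dz.
\]
The integral converges in norm on $L^2(D)$, and the identity follows by applying Cauchy's theorem on each eigenspace. By \eqref{eq1.3},
\[
\|S_\lambda^\delta\|_{p\to p}\leq C\int_{-\pi}^\pi|\theta|^{\delta-1-\delta_p}\,d\theta,
\]
which is finite when $\delta>\delta_p$.

Clearly $S_\lambda^\delta h\to h$ uniformly when $h$ is a finite combination of eigenfunctions. So convergence follows if such combinations approximate every $h\in C_0(D)$ uniformly, for then they are also dense in $L^p(D)$, $p<\infty$. Let $P_t$ be the semigroup of the free process. Then $P_th\to h$ uniformly on $\R^d$ as $t\to0^+$, and the strong Markov property gives
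\[
\|P_th-P_t^Dh\|_\infty\leq\sup\{|P_sh(x)|:\ s\leq t,\ x\notin D\}\to0.
\]
Since the eigenfunction expansion of $P_t^Dh$ converges uniformly, the approximation follows.

It remains to prove the last assertion, and by duality we may take $p=1$. Suppose $\delta>0$ and $\sup_\lambda\|S_\lambda^\delta\|_{1\to1}<\infty$. Assume $0\in D$, and let $F(\tau)=(1-\tau)_+^\delta$ for $\tau\geq0$. By scaling, the operators $F(A_{kD})$, $k\geq1$, are uniformly bounded on $L^1(kD)$. Extend $A_{kD}$ by zero to $L^2(\R^d)$. For $h\in C_c^\infty(\R^d)$ and large $k$ we have $A_{kD}h=\one_{kD}Ah$, which tends to $Ah$ in $L^2$. As $C_c^\infty(\R^d)$ is a core for $A$, it follows from \cite[Theorems VIII.20 and VIII.25]{ReeSim} that $F(A_{kD})h\to F(A)h$ in $L^2$. By Fatou's lemma, $F(|\xi|^\alpha)$ is a Fourier multiplier of $L^1(\R^d)$. The quotient $(1-|\xi|^2)/(1-|\xi|^\alpha)$ is smooth and positive for $\xi\neq0$, so
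\[
(1-|\xi|^2)_+^\delta=\eta_1(\xi)F(|\xi|^\alpha)+\eta_2(\xi)
\]
with $\eta_1,\eta_2\in C_c^\infty(\R^d)$. Hence the classical Bochner--Riesz kernel of order $\delta$ is integrable. This happens only when $\delta>(d-1)/2$; see \cite[Chapter IX]{Ste}.\hfill$\square$

\section{Proof of Lemmas \ref{lem5.1}--\ref{lem5.2}}\label{sec6}

\n{\bf Proof of Lemma \ref{lem5.1}}. Put $\nu=1/R$, and suppose first that $\alpha\geq1$. The inequality
\[
\|(\nu+|\xi|)^\beta\hat v\|\leq C\|(Q+\nu)^\beta v\|
\]
holds for $\beta=0$. It also holds for $\beta=\alpha/2$, because $\|Q^{\alpha/2}v\|^2=\cE(v)$. By interpolation it holds for $\beta=(\alpha-1)/2$.

Now let $\alpha<1$. We use the fact that the indicator of a bounded Lipschitz domain is a multiplier of $H^\beta(\R^d)$ for $0\leq\beta<1/2$; see \cite{Str} or \cite[Section 1.4.4]{Grv}. Writing $|h|_\beta=\||\xi|^\beta\hat h\|$, we deduce that
\begin{equation}\label{eq6.1}
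|\one_Dh|_\beta\leq C|h|_\beta,\quad h\in H^\beta,\quad0\leq\beta<1/2.
\end{equation}
Indeed, the part of $h$ with frequencies $|\xi|\geq1$ has $H^\beta$ norm at most $C|h|_\beta$. The other part and its gradient are bounded pointwise by $C|h|_\beta$, since $2\beta<d$. After multiplication by a fixed cutoff equal to $1$ on $D$, its $H^1$ norm is therefore at most $C|h|_\beta$.

We claim that for each integer $k\geq0$ with $\beta=k\alpha/2<1/2$,
\begin{equation}\label{eq6.2}
\|Q^\beta(\one_Dh)\|\leq C|h|_\beta,\quad h\in H^\beta.
\end{equation}
This is trivial for $k=0$, and for $k=1$ it is \eqref{eq6.1}. Let $k\geq2$ and $u=\one_Dh$. Then $u\in H^\beta\cap\cF$ and $Au\in H^{\beta-\alpha}\subset L^2$. Hence $u$ is in the domain of $A_D$, and $A_Du=\one_DAu$ is obtained from $Au$ by discarding the exterior remainder. By the case $k-2$ and \eqref{eq6.1},
\[
\|Q^\beta u\|=\|Q^{\beta-\alpha}(\one_DAu)\|\leq C|Au|_{\beta-\alpha}=C|u|_\beta\leq C|h|_\beta.
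\]
This proves \eqref{eq6.2} by induction.

The interval $[(1-\alpha)/2,1/2)$ has length $\alpha/2$, so it contains a number $\beta=k\alpha/2$. For this $\beta$, \eqref{eq6.2} implies
\[
\|(Q+\nu)^\beta(\one_Dh)\|\leq C\|(\nu+|\xi|)^\beta\hat h\|,
\]
uniformly in $\nu$. Interpolating with the case $\beta=0$, we obtain the same inequality for $\beta=(1-\alpha)/2$. Thus
\[
|\langle v,h\rangle|=|\langle\Lambda v,\Lambda^{-1}(\one_Dh)\rangle|\leq C\|\Lambda v\|\,\|(\nu+|\xi|)^{(1-\alpha)/2}\hat h\|,
\]
and the lemma follows on taking the supremum over $h$.\hfill$\square$

\bigskip
\n{\bf Proof of Lemma \ref{lem5.2}}. By density it suffices to prove the estimate for $v,h\in C_c^\infty(\R^d)$, with a constant that does not involve $D$. By translation and scaling we may take $y=0$ and $R=1$. Then $W(x)=\langle x\rangle^\gamma$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. We must show that $WAW^{-1}-A$ is bounded from $H^{(\alpha-1)/2}$ to $H^{(1-\alpha)/2}$.

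Choose an even function $\eta\in C_c^\infty(\R^d)$ equal to $1$ near the origin. Write $A=A_0+A_1$, where $A_1$ is convolution with
\[
k_1(x)=-c_{d,\alpha}(1-\eta(x))|x|^{-d-\alpha}.
\]
Then $A_0$ is convolution with a compactly supported distribution $k_0$, so its symbol $a_0$ is smooth. For $|\xi|\geq1$, the difference $a_0(\xi)-|\xi|^\alpha$ decreases rapidly together with all its derivatives. Hence $a_0\in S^\alpha_{1,0}$.

For $x-x'$ in a neighborhood of the support of $k_0$ we can write
\[
\frac{W(x)}{W(x')}-1=\sum_{j=1}^d(x_j-x_j')\,b_j(x,x'),
\]
where the $b_j$ and all their derivatives are bounded on $\R^{2d}$. So $WA_0W^{-1}-A_0$ is the pseudodifferential operator with amplitude $i\sum_jb_j(x,x')\,\partial_ja_0(\xi)$. It has order $\alpha-1$, and therefore maps $H^{(\alpha-1)/2}$ to $H^{(1-\alpha)/2}$; see \cite[Chapter VI]{Ste}.

The kernel of $WA_1W^{-1}$, together with its derivatives of order at most one in each of $x$ and $x'$, is bounded by a constant times
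\[
\langle x-x'\rangle^{-d-\alpha}\langle x\rangle^\gamma\langle x'\rangle^{-\gamma}.
\]
This majorant defines a bounded operator on $L^2$. Indeed, where $|x|\leq2|x'|+2$ it is at most $C\langle x-x'\rangle^{-d-\alpha}$, an integrable convolution kernel. Elsewhere it is at most $C\langle x\rangle^{\gamma-d-\alpha}\langle x'\rangle^{-\gamma}$, which is square integrable on $\R^{2d}$ because $d/2<\gamma<d/2+\alpha$. Thus $WA_1W^{-1}$ maps $H^{-1}$ to $H^1$. The same is true of $A_1$, and the proof is complete.\hfill$\square$

\end{document}
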